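\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathsf{d}}

\begin{document}
\title{Hausdorff measure of typical nonconformal repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hausdorff measure and the measures of full dimension of a repeller of a smooth nonconformal map in dimension $d$. A conformal repeller has positive and finite Hausdorff measure by the work of Bowen and Ruelle, whereas Peres showed that the carpets of Bedford and McMullen usually have infinite measure. We prove that almost every perturbation restores the conformal picture. Suppose that the singularity dimension lies between $d-1$ and $d$, and that the map satisfies a pinching condition, which holds for all linear, conformal or bunched maps and for all maps with a dominant direction. Then for almost every small $C^r$ perturbation the repeller has positive and finite Hausdorff measure in its singularity dimension. This measure is comparable to the unique ergodic measure of full dimension, which is Gibbs and Bernoulli.
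\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a compact invariant set of a smooth expanding map. How large is $K$, and which invariant measures see all of it? One would like to find the Hausdorff dimension of $K$ and its Hausdorff measure in that dimension, to decide whether exactly one ergodic measure has the same dimension, and to describe that measure. These problems are surveyed by Gatzouras and Peres \cite{GP} and by Chen and Pesin \cite{CP}.

For a mixing conformal repeller they are all settled by one theorem of Bowen \cite{Bo} and Ruelle \cite{Ru}. The dimension $s$ is the zero of a pressure function, $0<\HH^s(K)<\infty$, and the restriction of $\HH^s$ to $K$ is comparable to a Gibbs measure, the only ergodic measure of full dimension.

The first nonconformal examples behave differently. They are the carpets of Bedford \cite{Be} and McMullen \cite{Mc}, invariant under $(x,y)\mapsto(lx,my)$ mod $1$. Kenyon and Peres \cite{KP} found a measure of full dimension on every compact invariant set of this map. For carpets given by a shift of finite type, Yayama \cite{Y} proved uniqueness in many cases, showed that the measure need not be Gibbs, and asked what happens for maps that are not diagonal. Feng \cite{Fe} then proved uniqueness for all irreducible shifts of finite type. But the link with Hausdorff measure is lost: by a theorem of Peres \cite{Pe}, a Bedford--McMullen carpet has infinite measure in its dimension unless all its nonempty rows have the same size. In dimension three there may be no measure of full dimension at all \cite{DS}.

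Diagonal maps are expected to be exceptional. For a typical map the dimension should be the \emph{singularity dimension} $s(f)$ of Falconer \cite{Fa}, which is always an upper bound \cite{Z,FS1}. This was confirmed by B\'ar\'any, Hochman and Rapaport \cite{BHR} for separated, strongly irreducible planar self-affine sets, by Feng and Simon \cite{FS2} for certain transversal families, and recently by Li, Pan, Tong and Xu \cite{LPTX} for generic surface repellers. These results do not decide whether the Hausdorff measure is positive. That question has been studied for planar self-affine sets with a dominated splitting \cite{Sh,BKY,Ba}. In dimension greater than one, B\'ar\'any \cite{Ba} reduced it to the boundedness of certain projected densities, and verified this for some classes of examples.

In this paper we prove the whole of the Bowen--Ruelle theorem for typical nonconformal repellers of codimension less than one, under a pinching condition. Let $K_0$ be a repeller of a map $f_0$ in $\R^d$ or $\T^d$, with $d-1<s(f_0)<d$. Our Condition [P] holds if $f_0$ is linear, diagonal or not, if it is conformal or bunched, or if it has a dominant direction. We show in Theorem \ref{main} that for almost every $C^r$ perturbation $f$ of $f_0$, with $s=s(f)$,
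\[
0<\HH^{s}(K_f)<\infty .
\]
Moreover, $\HH^s$ on $K_f$ is comparable to the unique ergodic measure of full dimension, and this measure is Gibbs and Bernoulli. We do not assume that $K_0$ is totally disconnected or that it has a dominated splitting.

The main task is to bound the mass of a thin tube around a curve by a constant times the volume of the tube, simultaneously for all the curves obtained by iterating line segments (Theorem \ref{tube}). We perturb by independent bumps at every scale. Random perturbations of this kind go back to Moreira and Yoccoz \cite{MY}. Combining concentration of measure with a union bound over slices is the method of Peres and Rams \cite{PR} and of Shmerkin and Suomala \cite{SS} for random fractals. Their independence between locations and between scales is not available for a repeller, because orbits keep returning to the same bumps and the curves themselves depend on the perturbation. We replace it by the observation that, when $s>d-1$, only a small part of the mass of a tube ever visits a given bump. This is the information that Talagrand's convex distance inequality \cite{Ta} requires.

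Section \ref{bg} collects the results that we quote. In Section \ref{part1} we state Theorem \ref{main} and reduce it to the estimate for tubes, which is proved in Section \ref{part2}. Section \ref{examples} applies the theorem to carpets, toral endomorphisms and Julia sets, and Section \ref{problems} lists the cases that remain open.

\section{Background}\label{bg}
We work in $\R^d$ or $\T^d$. A compact set $K$ is a \emph{repeller} of a $C^2$ map $f$ if $f(K)=K$, the map $f|_K$ is topologically mixing, $Df$ expands some Riemannian metric on $K$, and $K$ is the set of points whose forward orbits stay in some bounded neighborhood $U$ of $K$. Every map $g$ that is $C^1$ close to $f$ has a repeller $K_g$, and $g|_{K_g}$ is conjugate to $f|_K$ by a homeomorphism close to the identity. The image of a point under this conjugacy is its \emph{continuation}.

A repeller has Markov partitions $\{R_i\}$ of arbitrarily small diameter, which code it by a mixing shift of finite type $\Sigma$. For an allowable word $w$ of length $|w|$, let $R_w\subset K$ be the image of the cylinder $[w]$. Interiors of these sets are taken in $K$. For $0\le q\le1$ put
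\[
\Phi_q(w)=\max_{x\in R_w}\frac{\|Df^{|w|}(x)\|^q}{|\det Df^{|w|}(x)|},
\qquad
P_f(q)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\Phi_q(w).
\]
Clearly $\Phi_q(ww')\le\Phi_q(w)\Phi_q(w')$. The quotient above is Falconer's singular value function $\varphi^{d-q}$ of the matrix $Df^{|w|}(x)^{-1}$. The \emph{singularity dimension} $s(f)$ is the value of $s$ at which the pressure of $\varphi^s((Df^n)^{-1})$ vanishes. Thus, if $d-1<s(f)<d$, then $q=d-s(f)$ is the unique zero of the continuous increasing function $P_f$.

\begin{theorem}\textnormal{\cite{CPZ}}\label{cpz}
The function $f\mapsto s(f)$ is continuous in the $C^2$ topology.
\end{theorem}

\begin{theorem}\textnormal{\cite{FS1}}\label{fs}
If an ergodic measure $\nu$ on $K$ has Hausdorff dimension at least $s$, then
$h_\nu(f)+\lim_n\frac1n\int\log\varphi^s((Df^n)^{-1})\,d\nu\ge0$.
\end{theorem}

We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

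\begin{theorem}\textnormal{\cite[Theorem 5.5]{Fe}}\label{feng}
Let $\Phi$ be a positive submultiplicative function on the words of $\Sigma$, with pressure $P$. Suppose that there are $c>0$ and $n_*$ such that any two words $I,J$ can be joined by a word $H$ of length $n_*$ with
\begin{equation}\label{qm}
\Phi(IHJ)\ge c\,\Phi(I)\Phi(J).
\end{equation}
Then $\Phi$ has a unique equilibrium state $\bar\mu$. It is ergodic and has the Gibbs property $\bar\mu[w]\asymp e^{-P|w|}\Phi(w)$.
\end{theorem}

For a subset $A$ of a finite product of probability spaces, and a point $\xi=(\xi_Q)$ of the product, the \emph{convex distance} is
\[
d_T(\xi,A)=\sup\Big\{\inf_{\xi'\in A}\sum_{Q:\,\xi_Q\ne\xi'_Q}c_Q\ :\ c_Q\ge0,\ \sum_Q c_Q^2=1\Big\}.
\]

\begin{theorem}\textnormal{\cite{Ta}}\label{tal}
For every $u\ge0$, we have $\PP(A)\,\PP(d_T(\cdot,A)\ge u)\le e^{-u^2/4}$.
\end{theorem}

\section{Main Result-Part 1}\label{part1}
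We first describe the perturbations and the hypothesis on the unperturbed map.\\

\noindent\textbf{\underline{Setting (A)}} Fix integers $d\ge2$ and $r\ge2$. Let $K_0\subset U$ be a repeller of a $C^r$ map $f_0$, with $d-1<s(f_0)<d$. For $k\ge3$, let $\QQ_k$ be the set of half-open dyadic cubes of side $2^{-k}$ that meet $U$. For $Q\in\QQ_k$, let $x_Q$ be its center and $Q^*$ the concentric closed cube of side $4\cdot2^{-k}$. Put $\chi_Q(x)=\chi(2^k(x-x_Q))$, where $\chi$ is a smooth function equal to $1$ on $[-1,1]^d$ and supported in $(-2,2)^d$. Let $\omega=(\xi_Q,L_Q)_Q$ consist of independent random variables. Each $\xi_Q\in\R^d$ has a fixed Lipschitz density $\vartheta$ supported in the unit ball, and each $L_Q$ is uniformly distributed among the $d\times d$ matrices with entries in $[-1,1]$. Given $\epsilon_0>0$ and a map $f_1$ with $\|f_1-f_0\|_{C^r}\le\epsilon_0$, define
\[
f_\omega(x)=f_1(x)+\sum_{k\ge3}a_k\sum_{Q\in\QQ_k}\chi_Q(x)\big(\xi_Q+2^kL_Q(x-x_Q)\big),
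\qquad a_k=\epsilon_02^{-(r+1)k}.
\]
The series converges in $C^r$, and $\|f_\omega-f_0\|_{C^r}=O(\epsilon_0)$.\\

\noindent\textbf{Condition [P]:} There is a continuous $Df_0$-invariant field of proper subspaces $E(x)\subset\R^d$, $x\in K_0$, possibly $E=\{0\}$, with the following property. Let $\alpha_n(x)$ be the smallest singular value of the map induced by $Df_0^n(x)$ on $\R^d/E$. Then for some $C>0$ and $\theta<1$, and all $x\in K_0$ and $n\ge1$,
\[
\|Df_0^n(x)|_{E(x)}\|\le C\theta^n\alpha_n(x),\qquad
\|Df_0^n(x)\|\,\|Df_0^n(x)^{-1}\|\le C\theta^n\alpha_n(x).
\]

\begin{theorem}\label{main}
Let Setting (A) and Condition [P] hold, and let $\epsilon_0$ be small enough, depending only on $f_0$ and $r$. Then for almost every $\omega$ the following hold for $f=f_\omega$, $K=K_f$ and $s=s(f)$.
\begin{enumerate}
\item[(a)] There is an ergodic measure $\bar\mu$ on $\Sigma$ with $\bar\mu[w]\asymp\Phi_{d-s}(w)$. Its image $\mu$ on $K$ has a Bernoulli natural extension.
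\item[(b)] There is $C$ such that $\mu(B(x,u))\le Cu^s$ for all $x$ and all $u>0$.
\item[(c)] $\HH^s(X)\asymp\mu(X)$ for all Borel sets $X\subset K$. In particular $0<\HH^s(K)<\infty$. The number of balls of radius $u<1$ needed to cover $K$ is $\asymp u^{-s}$.
\item[(d)] $\mu$ is the unique ergodic measure of full Hausdorff dimension on $K$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $f_1$ is arbitrary, the property $0<\HH^{s(f)}(K_f)<\infty$ is prevalent, in the sense of \cite{HSY}, in a $C^r$ neighborhood of $f_0$. It need not hold for every $f$ (Example \ref{carpet}).
\end{remark}

\noindent\textbf{Convention:} The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $\omega$ in Sections \ref{pfa}--\ref{pfcd}, and elsewhere only when this is indicated.

\subsection{Curves and inverse branches.}\label{geom}
Let $d_*$ be the distance in a Riemannian metric that $f_0$ expands, and put $\dd(x)=d_*(x,K_0)$. Fix a small $\varrho>0$ and let $W=\{\dd\le\varrho\}$. Next fix $\eta>0$ much smaller than $\varrho$, and then a small $C^2$ neighborhood $\UU$ of $f_0$. We take $\epsilon_0$ so small that $f_\omega+z\in\UU$ for all $\omega$ and all vectors $|z|\le\epsilon_0$, and that $d-1<s(f_\omega)<d$ (Theorem \ref{cpz}).

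An \emph{orbit} is a sequence $x_0,\dots,x_n$ in $W$ with $x_{j+1}=g_j(x_j)$ and $g_j\in\UU$. We write $F=g_{n-1}\circ\dots\circ g_0$. There are $1<\lambda<\Lambda$ such that every $g\in\UU$ has $\|Dg\|\le\Lambda$ on $W$ and multiplies the $d_*$-distance of nearby points of $W$ by at least $\lambda$. Hence two orbits that stay close to each other satisfy
\begin{equation}\label{shadow}
|x_j-\tilde x_j|\le C\big(\lambda^{j-n}|x_n-\tilde x_n|+\max_i\|g_i-\tilde g_i\|_\infty\big).
\end{equation}
Since $K_0$ contains all its preimages in $U$, we have $\dd(f_0x)\ge\lambda\dd(x)$ on $W$. So for $\UU$ small every orbit satisfies $\dd(x_j)\le\lambda^{j-n}\dd(x_n)+\eta/2$. In particular there is $j_0$ such that
\begin{equation}\label{deep}
\dd(x_j)\le\eta\quad\text{whenever }j\le n-j_0 .
\end{equation}

The first inequality of Condition [P] gives invariant cones in the usual way, by means of adapted norms \cite{Go}. There are continuous fields of closed cones $\CC(x)\subset\CC^+(x)$ on $W$, with nonempty interior and transverse to $E$ on $K_0$, such that
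\[
Dg(x)\,\CC^+(x)\subset\CC(gx)\quad(g\in\UU),\qquad
\CC(x)\subset\CC^+(x')\quad\text{for $x'$ near $x$.}
\]
If $E=\{0\}$, both cones are $\R^d$. The constants in the next lemma do not depend on $\eta$.

\begin{lemma}\label{distortion}
There is $\theta<1$ such that along every orbit, for unit vectors $v\in\CC^+(x_0)$ and all $v'\in\R^d$,
\begin{gather}
\|DF\|\,\|DF^{-1}\|\le C\theta^n|DFv|,\label{pinch}\\
|D^2F(v,v')|\le C|DFv|\,|DFv'|,\label{second}
\end{gather}
where $DF=DF(x_0)$ and $DF^{-1}$ is its inverse. Consequently:
\begin{enumerate}
\item[(i)] Let $\sigma$ be a line segment whose direction $v$ lies in $\CC^+$, and whose successive images stay in $W$. Then $F\sigma$ has curvature at most $C$, and $\log|DFv|$ is $C$-Lipschitz in the arc length of $F\sigma$.
\item[(ii)] Suppose $\dd(x_n)=O(\eta)$. Let $G$ be the inverse branch of $F$ with $G(x_n)=x_0$, on a ball of radius $O(\eta)$ about $x_n$. For $v\in\CC(x_0)$, the field $V(y)=DF(Gy)v$ satisfies $\|DV\|\le C|V|$. The functions $|V|$, $\|DF\circ G\|$ and $|\det DF\circ G|$ vary by a bounded factor. If $B(y,u)$ lies in the domain of $G$, its image contains $B(Gy,cu/\|DF\|)$.
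\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in K_0$ and unit $v\in\CC^+(x)$ we have $|Df_0^n(x)v|\ge c\alpha_n(x)$. By Condition [P] there is $N$ such that \eqref{pinch} holds for $f_0^N$ on $K_0$ with $1/4$ in place of $C\theta^n$. By continuity it holds with $1/2$ for all orbits of length $N$. Multiplying along an orbit gives \eqref{pinch}.

Let $A_j$ be the derivative from time $j$ to time $n$, and let $v_j,v'_j$ be the images of $v,v'$ at time $j$. By the chain rule and \eqref{pinch},
\[
|D^2F(v,v')|\le C\sum_{j<n}\|A_j\|\,|v_j|\,|v'_j|
\le C\sum_{j<n}\|A_j\|\,\|A_j^{-1}\|\,|v_j|\,|v'_n|
\le C\sum_{j<n}\theta^{n-j}|v_n|\,|v'_n| .
\]
This is \eqref{second}. Taking $v'=v$ gives (i), and taking $v'$ arbitrary gives the bound on $DV$. The claim about $\|DF\circ G\|$ follows by using a basis of vectors in $\CC(x_0)$, and it implies the claim about balls. The determinant is controlled by \eqref{shadow}.
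\end{proof}

Now let $f=f_\omega$. An \emph{$f$-curve} is a curve $\gamma=g_{m-1}\circ\dots\circ g_0(\sigma)$ of length $|\gamma|\le\eta$, where $m\ge0$, $\sigma$ is as in Lemma \ref{distortion}(i), and every $g_j$ equals $f$, except that one of them may be $f+z$ with $|z|\le\epsilon_0$. It is \emph{plain} if $m\ge1$ and every $g_j$ equals $f$. A small translate of a plain $f$-curve is an $f$-curve if it lies in $W$; this is the reason for allowing $z$. We write $\tau(x)$ for the unit tangent and $|dx|$ for arc length. Since $\eta$ is small, $f$-curves are nearly straight.

Fix a Lipschitz function $0\le\psi\le1$ that equals $1$ on $\{\dd\le\eta\}$ and vanishes outside $\{\dd\le2\eta\}$. Put
\[
\psi_n=\prod_{j=0}^n\psi\circ f^j,\qquad K^n=\{x:\dd(f^jx)\le2\eta\text{ for }0\le j\le n\}.
\]

We use the continuation of one Markov partition of $K_0$, of diameter less than $\eta$ for all maps in $\UU$. Fix a point $o_i$ in the interior of each $R_i$. If $w$ ends in the letter $i$, let $V_w\supset R_w$ be the image of $B(o_i,2\eta)$ under the inverse branch of $f^{|w|-1}$ that takes $R_i$ to $R_w$. Distinct words with the same length and last letter give distinct branches, and hence disjoint sets $V_w$.

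A point $y$ with $\dd(y)\le2\eta$ is within $O(\eta)$ of some $o_i$. The inverse branches that take $y$ to its $n$th preimages in $K^n$ take $o_i$ to points of $K_f$ in distinct sets $R_w$, $|w|=n+1$. So by Lemma \ref{distortion}(ii),
\begin{equation}\label{sums}
\sum_{x\in K^n,\ f^nx=y}\frac{\|Df^n(x)\|^q}{|\det Df^n(x)|}\le C\sum_{|w|=n}\Phi_q(w),
\qquad
\int_{K^n}\|Df^n\|^q\,dx\le C\sum_{|w|=n}\Phi_q(w),
\end{equation}
where the second inequality is the integral of the first over $y$.

\subsection{Proof of (a).}\label{pfa}
Put $q=d-s$ and $\Phi=\Phi_q$. We show that \eqref{qm} holds almost surely. As in the work of Bonatti and Viana \cite{BV} and Park \cite{Pa}, we connect words through homoclinic orbits.

Fix a periodic point $p\in K_0$ and a nonperiodic point $y\in K_0$ that is mapped to $p$ by an iterate of $f_0$. Every nonempty open subset of $K_0$ is mapped onto $K_0$ by all large iterates. So there are $n_0$ and distinct points $z_1,\dots,z_{2d}\in K_0\cap B(p,\eta/2)$ with $f_0^{n_0}z_i=y$. We use the same letters for the continuations of these points. Let $G_j$ be the inverse branch of $f^j$ on $B(p,2\eta)$ that keeps $p$ on its own orbit. Put
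\[
A_i=Df^{n_0}(z_i),\qquad
\LL_j=\big\{(Df^j(G_jz_i)v)_{i=1}^{2d}:v\in\R^d\big\}\subset(\R^d)^{2d}.
\]

\begin{lemma}\label{twist}
Almost surely, for every $0<c<1$,
\begin{equation}\label{span}
\limsup_{j\to\infty}\ \inf\Big\{\max_i|\langle e,A_iv_i\rangle|:\ |e|=1,\ (v_i)\in\LL_j,\ c\le|v_i|\le c^{-1}\Big\}>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be the set of all points $f^jz_i$ and $G_jz_i$, $j\ge1$. It contains the orbit of $p$ and accumulates only there, so it is compact. It contains no $z_i$, because $y$ is not periodic. Thus for some $k$ the cubes $Q_i\in\QQ_k$ containing the points $z_i$ have enlargements $Q_i^*$ that are disjoint from each other and from $X$. There are countably many choices of cubes, so we fix them and work on the event just described. We also fix all the variables other than $(\xi_{Q_i},L_{Q_i})_i$. Let $g$ be the map obtained by setting the latter to zero.

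The maps $f$ and $g$ agree near $X$. Hence $p$ and the points $fz_i$ are determined by $g$, and the subspaces $\LL_j$ are determined by $g$ and $\mathbf z=(z_i)$. Furthermore,
\begin{gather*}
\xi_{Q_i}=a_k^{-1}(fz_i-gz_i)-2^kL_{Q_i}(z_i-x_{Q_i}),\\
A_i=Dg^{n_0-1}(fz_i)\big(Dg(z_i)+a_k2^kL_{Q_i}\big).
\end{gather*}
By the first formula, $(\xi_{Q_i},L_{Q_i})_i$ is a Lipschitz function of $(z_i,L_{Q_i})_i$. So it suffices to show that, for each $\mathbf z$, \eqref{span} holds for almost all $(L_{Q_i})$. By the second formula we may use the matrices $A_i$ as variables instead.

Fix $\mathbf z$ and a limit point $\LL$ of the $d$-dimensional spaces $\LL_j$. If \eqref{span} fails, there are $e\ne0$ and $(v_i)\in\LL$, with all $v_i\neq0$, such that $\langle e,A_iv_i\rangle=0$ for every $i$. These are $2d$ independent linear conditions on $(A_i)$. Up to scaling, $e$ and $(v_i)$ depend on only $2d-2$ parameters. Hence such $(A_i)$ form a null set.
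\end{proof}

Fix $\omega$ satisfying \eqref{span}, and let $I$ be a word. There is $n_1$, independent of $I$ and $j$, such that some inverse branch $G$ of $f^n$, $n=|I|+n_1$, takes $G_j(B(p,2\eta))\cap K$ into the interior of $R_I$. Let $x=GG_jp$, and choose a unit vector $v\in\CC(x)$ with $|Df^n(x)v|\ge c\|Df^n(x)\|$. Define
\[
V^0(z)=Df^n(Gz)v,\qquad V(z)=Df^{n+j}(GG_jz)v=Df^j(G_jz)V^0(G_jz).
\]
By Lemma \ref{distortion}(ii), $|V(z)|\asymp|V(p)|$ and $\|DV\|\le C|V(p)|$. Applying the same lemma to $V^0$ and $G_j$, and then \eqref{pinch}, we get
\[
|V(z)-Df^j(G_jz)V^0(G_jp)|\le C\|Df^j(G_jz)\|\,|V^0(G_jp)|\sup\|DG_j\|\le C\theta^j|V(p)| .
\]
So $(V(z_i)/|V(p)|)_i$ is within $C\theta^j$ of $\LL_j$, with constants independent of $I$ and $j$. By \eqref{span} we can fix $j$ such that
\[
\max_i|\langle e,Df^{n_0}(z_i)V(z_i)\rangle|\ge c|V(p)|\ge c'\|Df^{|I|}(x)\|
\]
for every $I$ and every unit vector $e$. By the bound on $DV$, this remains true, with smaller constants, if $y$ is replaced by any $y'$ in a fixed neighborhood and $z_i$ by the nearby preimage $z_i'$ of $y'$.

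There is $n_2$ such that, for every word $J$, this neighborhood contains a point $y'\in K$ with $f^{n_2}y'$ in the interior of $R_J$. Let $e$ be the direction most expanded by $Df^{n_2+|J|}(y')$. For a suitable $i$, the point $x'=GG_jz'_i$ then satisfies
\[
\|Df^{\,|I|+n_*+|J|}(x')\|\ge c\,\|Df^{|I|}(x)\|\,\|Df^{|J|}(f^{n_2}y')\|,\qquad n_*=n_1+j+n_0+n_2 .
\]
It lies in $R_{IHJ}$ for a word $H$ of length $n_*$. With bounded distortion this gives \eqref{qm}. Since $P_f(q)=0$, Theorem \ref{feng} provides an ergodic measure with $\bar\mu[w]\asymp\Phi(w)$.

The Bernoulli property follows as in \cite{Pi,Mo}. The Gibbs property, submultiplicativity and \eqref{qm} give
\[
\bar\mu\big([I]\cap\sigma^{-|I|-n}[J]\big)\asymp\bar\mu[I]\,\bar\mu[J]\qquad(n\ge n_*),
\]
where $\sigma$ is the shift. The lower bound implies weak mixing, and with the upper bound this implies mixing \cite{O}. A mixing process that satisfies both bounds is $\psi$-mixing \cite{Br}. It is therefore weak Bernoulli, and its natural extension is Bernoulli \cite{FO}. The same holds for the factor $\mu$.

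\subsection{Proof of (b).}\label{pfb}
Fix a smooth probability density $\phi$ supported in the unit ball, and put $\phi_\delta(x)=\delta^{-d}\phi(x/\delta)$. For a plain $f$-curve $\gamma$ define
\begin{equation}\label{defI}
I_N^\delta(\gamma)=\int_\gamma\int\phi_\delta(x'-x)\,\psi_N(x')\,|Df^N(x')\tau(x)|^q\,dx'\,|dx|,
\qquad S_N=\int_{K^N}\|Df^N\|^q\,dx .
\end{equation}
By \eqref{sums} and (a), the sequence $S_N$ is bounded. So Theorem \ref{tube} below, whose proof uses only Section \ref{geom}, gives almost surely
\begin{equation}\label{tubebound}
\limsup_{N\to\infty}\ \sup_\gamma I_N^\delta(\gamma)\le C\qquad\text{for all }\delta=2^{-i}.
\end{equation}

Let $\nu_N=\psi_N\|Df^N\|^q\,dx$. If $|w|=N+j_0+1$, then $\psi_N=1$ on $V_w$ by \eqref{deep}, and so $\nu_N(V_w)\ge c\Phi(w)\ge c\bar\mu[w]$. These sets $V_w$ have bounded overlap, and their diameters tend to zero. Hence for every open ball $B$,
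\begin{equation}\label{munu}
\mu(B)\le C\liminf_{N\to\infty}\nu_N(B).
\end{equation}

It suffices to treat $B=B(x,u)$ with $x\in K$ and $u$ small. Let $m$ be the largest integer with $u\|Df^m(x)\|\le c_0\eta$, where $c_0$ is a small constant. Put $F=f^m$ and $J=|\det DF(x)|$. The cone $\CC(x)$ contains a ball of definite radius about a unit vector. So it contains unit vectors $v_1,\dots,v_d$ with
\[
|\det(v_1,\dots,v_d)|\ge c,\qquad |DF(x)v_i|\asymp\|DF(x)\|\asymp u^{-1}.
\]
Then $\|Df^N\|^q\le C\sum_i|Df^Nv_i|^q$.

Fix $v=v_i$, and let $\Pi$ be a cube of side $4u$ centered at $x$, with one edge parallel to $v$. For $c_0$ small, Lemma \ref{distortion}(ii) applies on $\Pi$. The images of the segments of $\Pi$ parallel to $v$ are plain $f$-curves $\gamma_z$, indexed by a $(d-1)$-dimensional cube of side $4u$. They foliate $F\Pi$, their unit tangent field $\tau$ is $C$-Lipschitz, and Lebesgue measure on $F\Pi$ is $\asymp uJ\,|dy|\,dz$. Changing variables,
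\[
\int_B\psi_N|Df^Nv|^q\,dx\le\frac{C}{u^qJ}\int_{FB}\psi_{N-m}(y')\,|Df^{N-m}(y')\tau(y')|^q\,dy' .
\]
For small $\delta$ and $y'\in FB$ we have $\int_{F\Pi}\phi_\delta(y'-y)\,dy=1$. Insert this factor and replace $\tau(y')$ by $\tau(y)$. Since $q<1$, the error is at most $C\delta^qS_{N-m}$. So the last integral is at most
\[
CuJ\int I_{N-m}^\delta(\gamma_z)\,dz+C\delta^q .
\]
Let $N\to\infty$, use \eqref{tubebound}, and then let $\delta\to0$. With \eqref{munu} we obtain
\[
\mu(B)\le Cu^{-q}J^{-1}\cdot uJ\cdot u^{d-1}=Cu^s .
\]

\subsection{Proof of (c) and (d).}\label{pfcd}
By (b), $\mu(X)\le C\HH^s(X)$ for all Borel sets $X$, and at least $cu^{-s}$ balls of radius $u$ are needed to cover $K$.

For the opposite inequalities, stop each sequence of $\Sigma$ at its first prefix $w$ with $\max_{R_w}\|Df^{|w|}\|\ge u^{-1}$. The resulting cylinders partition $\Sigma$. For such a word, $V_w$ contains the $cu$-neighborhood of $R_w$ and has volume $\asymp u^q\Phi(w)$, by Lemma \ref{distortion}(ii). Comparing volumes, we can cover $R_w$ by at most $Cu^{q-d}\Phi(w)\le Cu^{-s}\bar\mu[w]$ balls of radius $u$. Summing over all $w$ bounds the covering number of $K$. Summing over those $w$ for which $R_w$ meets a compact set $X$, and letting $u\to0$, gives $\HH^s(X)\le C\mu(X)$. In particular $\HH^s(K)<\infty$, and the inequality extends to Borel sets by regularity. This proves (c).

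By (c), both $K$ and $\mu$ have dimension $s$. If $\nu$ is an ergodic measure of dimension $s$, then by Theorem \ref{fs} any invariant lift of $\nu$ to $\Sigma$ is an equilibrium state of $\Phi$. By Theorem \ref{feng} the lift is $\bar\mu$, so $\nu=\mu$. This proves (d).

\section{Main Result-Part 2}\label{part2}
It remains to estimate the quantities \eqref{defI}.

\begin{theorem}\label{tube}
Let Setting (A) and Condition [P] hold, and let $\epsilon_0$ be small enough. There is an integer $N_1$ such that for almost every $\omega$, with $f=f_\omega$ and $q=d-s(f)$,
\[
I_N^\delta(\gamma)\le C(\omega)\max_{j\le N}S_j
\]
for every plain $f$-curve $\gamma$, every $\delta=2^{-i}$ with $i\ge1$, and every $N\ge N_1i$.
\end{theorem}

We apply concentration twice. The first application shows that the mass along an $f$-curve grows at a very small exponential rate. The second uses this to show that halving $\delta$ changes $I_N^\delta$ by only a positive power of $\delta$.

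\subsection{Choice of constants.}\label{constants}
Put $q_*=d-s(f_0)$, $q_0=q_*/2$ and $t_0=(1-q_*)/2$. Let $Y$ be a finite $(\eta/100)$-dense subset of $\{\dd\le\varrho/2\}$. When a level $k$ has been chosen, we write
\[
\rho=2^{-k},\qquad a=a_k,\qquad \ell=\lfloor\beta_0k\rfloor .
\]
We fix $\beta_0>0$ and then $b>0$ so small that for all $k$,
\begin{equation}\label{gain}
\lambda^{-\ell t_0}+\rho^{t_0}+\ell(\Lambda^\ell\rho)^{t_0}+\ell\,|Y|^\ell\rho^{t_0}\le C\rho^b .
\end{equation}
Fix $N_1$ with $\lambda^{N_1}\ge4$, and define $\beta$ and $\kappa_0$ by
\begin{equation}\label{kappa}
\beta=\frac{q_0}{2d+2(d+1)(r+1)},\qquad e^{\kappa_0N_1}=2^{\min(\beta b,\,q_0)/4}.
\end{equation}
None of these numbers depends on $\epsilon_0$.

Choose $q_1\in(q_*,1-t_0)$ with $P_{f_0}(q_1)<\kappa_0/2$, and put $t=1-q_1>t_0$. For some $n$ we have $\sum_{|w|=n}\Phi_{q_1}(w)<e^{\kappa_0n/2}$ for $f_0$, and hence for all nearby maps. By submultiplicativity and Theorem \ref{cpz}, we can take $\epsilon_0$ so small that for \emph{every} $\omega$,
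\begin{equation}\label{pressure}
q_0\le d-s(f_\omega)\le q_1,\qquad \sum_{|w|=n}\Phi_{q_1}(w)\le Ce^{\kappa_0n/2}\quad(n\ge1).
\end{equation}

\subsection{Mass along a curve.}
For an $f$-curve $\gamma$ let $\nu_n^\gamma$ be the measure $\psi_n|Df^n\tau|^{q_1}|dx|$ on $\gamma$. Define the random variables
\[
M_n=\max\Big\{1,\ \sup_{j\le n}\sup_\gamma\nu_j^\gamma(\gamma)\Big\},\qquad
\overline M_n=\max_{0\le j\le n}M_jM_{n-j}.
\]
Trivially $M_n\le\Lambda^n$. The following lemma is where $t>0$, that is, $s>d-1$, is used.

\begin{lemma}\label{pin}
For every $f$-curve $\gamma$, every $u>0$ and every ball $B$ of radius $u$:
\begin{enumerate}
\item[(i)] $\nu_n^\gamma(\gamma)\le C|\gamma|^tM_n$;
\item[(ii)] $\nu_n^\gamma\{x:f^jx\in B\}\le Cu^t\,\overline M_n$ for $0\le j\le n$;
\item[(iii)] $\nu_n^\gamma\{x:|f^jx-x|\le u\}\le Cu^t\,\overline M_n$ for $1\le j\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
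By Lemma \ref{distortion}(i) and induction on the iterate, there is $c_1>0$ with the following property. Suppose that an arc $I\subset\gamma$ contains a point $x$ with $\psi_n(x)>0$, and that $|I|\,|Df^j\tau(x)|\le c_1$ for some $j\le n$. Then $f^jI$ is an $f$-curve, and for all sets $X$,
\begin{equation}\label{push}
\nu_n^\gamma(I\cap f^{-j}X)\le C|Df^j\tau(x)|^{-t}\,\nu_{n-j}^{f^jI}(X).
\end{equation}

In (i) we may assume $|\gamma|\le c_1$. Take $I=\gamma$ and the largest $j\le n$ as above. If $j<n$, then $|Df^j\tau(x)|\ge c/|\gamma|$, and \eqref{push} gives (i). If $j=n$, the mass is at most $C|\gamma|\,|Df^n\tau(x)|^{q_1}\le C|\gamma|^t$.

For (ii) and (iii), associate to each $x\in\gamma$ with $\psi_n(x)>0$ the arc of points of $\gamma$ within arc distance $c_1/(2|Df^j\tau(x)|)$ of $x$. Cover $\{\psi_n>0\}$ by such arcs $I$, with centers $x_I$, and with multiplicity at most two. We claim that
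\begin{equation}\label{arcs}
\sum_I|Df^j\tau(x_I)|^{-t}\le CM_j .
\end{equation}
If some arc is all of $\gamma$, we use that arc alone, and the claim is clear. Otherwise each term is at most $C\int_I|Df^j\tau|^{q_1}|dx|$. For $j<j_0$ this proves the claim. For $j\ge j_0$ we have $\psi_{j-j_0}=1$ on $I$ by \eqref{deep}, so the sum is at most $C\nu_{j-j_0}^\gamma(\gamma)$.

On each $I$, the set in (ii) is mapped by $f^j$ into an arc of length $Cu$. The same is true of the set in (iii), because any two of its points satisfy
\begin{equation}\label{return}
d_*(f^jx,f^j\tilde x)\le d_*(x,\tilde x)+Cu\le\lambda^{-1}d_*(f^jx,f^j\tilde x)+Cu .
\end{equation}
Apply (i) to this arc, and then use \eqref{push} and \eqref{arcs}.
\end{proof}

\subsection{Concentration.}
For nonnegative random variables $X_n$ and $\kappa\in\R$, write $X_n\prec e^{\kappa n}$ if
\[
\|X_n\|_{L^p}\le C_{p,\kappa'}\,e^{\kappa'n}\qquad\text{for all }p<\infty\text{ and }\kappa'>\kappa,
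\]
uniformly in any further parameters. Exponents add under products, by H\"older's inequality. The maximum of $e^{Cn}$ variables that are uniformly $\prec e^{\kappa n}$ is again $\prec e^{\kappa n}$, since taking the maximum costs only a factor $e^{Cn/p}$ in $L^p$.

\begin{lemma}\label{conc}
Let $0\le Z\le e^{Cn}$. Suppose that, conditionally on a $\sigma$-algebra $\GG$, the variable $Z$ is a function of finitely many independent variables $\xi=(\xi_Q)$, and that there are $c_Q(\xi)\ge0$ with
\begin{equation}\label{persist}
Z(\xi)\le Z(\xi')+\sum_{Q:\,\xi_Q\ne\xi'_Q}c_Q(\xi)\qquad\text{for all }\xi,\xi' .
\end{equation}
If $\|c\|=(\sum_Qc_Q^2)^{1/2}\prec e^{\kappa n}$, then $|Z-\E(Z|\GG)|\prec e^{\kappa n}$.
\end{lemma}

\begin{proof}
Let $T=e^{\kappa'n}$ with $\kappa'>\kappa$. Conditionally on $\GG$, let $Z_0$ be a median of $Z$, and let $\pi$ be the probability that $\|c\|>T$. By \eqref{persist}, $Z(\xi)\le\sup_AZ+\|c(\xi)\|\,d_T(\xi,A)$ for every set $A$. Theorem \ref{tal}, with $A=\{Z\le Z_0\}$ and with $A=\{Z\le Z_0-nT\}$, gives
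\[
\PP(Z>Z_0+nT\,|\,\GG)\le\pi+2e^{-n^2/4},\qquad
(\tfrac12-\pi)\,\PP(Z\le Z_0-nT\,|\,\GG)\le e^{-n^2/4}.
\]
Hence $\PP(|Z-Z_0|>nT)\le4\E\pi+6e^{-n^2/4}$. By Markov's inequality, $\E\pi$ decays faster than every exponential in $n$. Since $Z\le e^{Cn}$, it follows that $\|Z-Z_0\|_{L^p}\le C_pnT$. By Jensen's inequality the same bound holds for $\E(Z|\GG)-Z_0$.
\end{proof}

\subsection{A finite list of curves.}
The $f$-curves depend on $\omega$ and may have arbitrarily long histories. We replace them by exponentially many curves with deterministic descriptions.

A \emph{datum} consists of a segment $\sigma\subset W$ tangent to $\CC^+$, an integer $m\ge0$, the time and value of the translation $z$ (if there is one), and points $\zeta_0,\dots,\zeta_m\in Y$. It is \emph{plain} if $m\ge1$ and there is no translation. For each $\omega$ it determines maps $g_0,\dots,g_{m-1}$. An \emph{orbit of the datum} is an orbit $x_0,\dots,x_m$ of these maps with $x_0\in\sigma$ and $|x_j-\zeta_j|\le\eta/10$ for all $j$. Let $\Gamma(\omega)$ be the set of endpoints $x_m$.

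For every $\omega$, the set $\Gamma(\omega)$ lies in an $f_\omega$-curve, which is plain if the datum is. Indeed, consider the convex hull of the starting points $x_0$. If its $j$th image has length at most $\eta$, then the next image is nearly straight and has endpoints at most $\eta/5$ apart, so it also has length at most $\eta$.

\begin{lemma}\label{net}
Given $C_0$, for each $n$ there is a deterministic list of at most $e^{Cn}$ data, all with $m\le Cn$, with the following property. For every $\omega$, each $f_\omega$-curve that meets $\{\dd\le3\eta\}$ is a union of boundedly many arcs, each within $e^{-C_0n}$ of the set $\Gamma(\omega)$ of a datum in the list. Distance is measured in the $C^1$ norm of parametrizations by $[0,1]$. Plain curves are approximated by plain data.
\end{lemma}

\begin{proof}
Cut the curve into boundedly many arcs such that each arc, and all its earlier images, have diameter less than $\eta/100$. Let $m_0$ be a large multiple of $n$.

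Suppose that an arc has a history longer than $m_0$. Write it as $F\gamma_1$, where $F$ consists of the last $m_0$ maps. Parametrize $\gamma_1$ by arc length $u\in[0,h]$. Let $v=\gamma_1'(0)$, $\sigma(u)=\gamma_1(0)+uv$ and $A=DF(\gamma_1(0))$. By Lemma \ref{distortion}(i),
\[
|\gamma_1-\sigma|\le Ch^2,\qquad |\gamma_1'-v|\le Ch,\qquad h|Av|\le C .
\]
Since $\|A^{-1}\|\ge|Av|^{-1}$, inequality \eqref{pinch} gives $\|A\|h^2\le C\theta^{m_0}$. By Lemma \ref{distortion}(ii), $|F\sigma(u)-F\gamma_1(u)|\le C\theta^{m_0}$, and
\[
h\,|DF(\sigma(u))v-DF(\gamma_1(u))\gamma_1'(u)|\le C\|A\|h^2+Ch|Av|\,\theta^{m_0}\le C\theta^{m_0}.
\]
So we may replace $\gamma_1$ by its tangent segment $\sigma$, and assume $m\le m_0$.

Now move $\sigma$ and $z$ to an $e^{-C'n}$-dense subset of the allowed segments and vectors, with $C'$ large, and choose $\zeta_j$ near the $j$th image. There are at most $e^{Cn}$ possibilities.
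\end{proof}

\subsection{Trajectories.}
Fix a datum from the list and a level $k$. A \emph{trajectory} is an orbit $x_0,\dots,x_m$ of the datum, together with an $f$-orbit $x'_0,\dots,x'_n$ with $x_0'\in K^n$. We weight trajectories in one of two ways, and write $Z$ for the total weight.\\

\noindent\emph{Case I.} Here $k=\lfloor\epsilon n\rfloor$ for a fixed $\epsilon>0$. We require $x'_0=x_m$, and the weight is given by $\nu_n^\gamma$. Thus
\[
Z=\int_\Gamma\psi_n\,|Df^n\tau|^{q_1}\,|dx| .
\]

\noindent\emph{Case II.} Here the datum is plain, $n=N_1i$, $k=\lfloor\beta i\rfloor$, and $\delta\in\{2^{-i},2^{1-i}\}$. We fix a point $y$ with $\dd(y)\le2\eta$, a matrix $\Theta$ with $\|\Theta\|\le1$, and $q\in[q_0,q_1]$. We require $x'_n=y$, and $Z=T_n^\delta(\Gamma,y,\Theta,q)$, where
\[
T_n^\delta(\gamma,y,\Theta,q)=\int_\gamma\ \sum_{f^nx'=y}\phi_\delta(x'-x)\,\psi_n(x')\,
\frac{|\Theta\,Df^n(x')\tau(x)|^q}{|\det Df^n(x')|}\ |dx| .
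\]
The parameters $y$ and $\Theta$ will stand for everything that happens after time $n$.\\

In both cases we may assume that $n$ is large. Condition on all the variables except $(\xi_Q)_{Q\in\QQ_k}$. Call a cube $Q\in\QQ_k$ \emph{frozen} if, for some value of these remaining variables, $Q^*$ contains
\begin{itemize}
\item a point $x_j$, $j\le m-\ell$, of an orbit of the datum; or
\item in Case II, a point $x'_j$, $j>n-\ell$, of an orbit from $K^n$ to $y$.
\end{itemize}
The other cubes of $\QQ_k$ are \emph{free}. Let $\GG$ be generated by all the variables except the $\xi_Q$ with $Q$ free.

Changing the $\xi_Q$, $Q\in\QQ_k$, moves $f$ by at most $Ca\le\rho$. By \eqref{shadow}, the frozen cubes of the first kind lie in at most $m$ balls of radius $C(\lambda^{-\ell}+\rho)$. Those of the second kind lie in at most $\ell|Y|^\ell$ balls of radius $C\rho$, as one sees by sorting the final parts of the orbits according to nearby points of $Y$.

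A trajectory \emph{visits} $Q$ if $Q^*$ contains one of $x_0,\dots,x_{m-1},x'_0,\dots,x'_{n-1}$. Its \emph{home} is the cube $Q_0\in\QQ_k$ that contains $x_m$. It is \emph{simple} if $Q_0$ is free and $Q_0^*$ contains none of $x_0,\dots,x_{m-1},x'_1,\dots,x'_{n-1}$. Let $Z^\flat$ be the total weight of the simple trajectories.

\begin{lemma}\label{traj}
In both cases, if $M_n\prec e^{\kappa n}$, then $|Z-\E(Z^\flat|\GG)|\prec\rho^{b/2}e^{\kappa n}$.
\end{lemma}

\begin{proof}
For a free cube $Q$, let $c_Q$ be the weight of the simple trajectories that visit $Q$. We claim that for every $\omega$,
\begin{equation}\label{three}
Z\le C\overline M_n,\qquad Z-Z^\flat\le Cn\rho^b\,\overline M_n,\qquad c_Q\le Cn\rho^b\,\overline M_n .
\end{equation}
Let $\gamma\supset\Gamma$ be an $f$-curve.

Consider Case I. The first inequality is clear. A trajectory that is not simple has one of the following three properties.
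\begin{enumerate}
\item Its home is frozen. Then $x_m$ lies in one of the balls described above, and Lemma \ref{pin}(ii) applies with $j=0$.
\item $|x_j-x_m|\le C\rho$ for some $j<m$. For each $j$, the argument of \eqref{return} confines $x_m$ to an arc of length $C\rho$, and Lemma \ref{pin}(i) applies.
\item $|x'_j-x'_0|\le C\rho$ for some $j\ge1$. Then Lemma \ref{pin}(iii) applies.
\end{enumerate}
With \eqref{gain} this proves the second inequality. A free cube can be visited by $x_j$ only if $j>m-\ell$, and such a visit confines $x_m$ to an arc of length $C\Lambda^\ell\rho$. Visits by $x'_j$ are covered by Lemma \ref{pin}(ii). This proves the third inequality.

In Case II, let $V(x'_0)$ be the image of $B(y,\eta)$ under the inverse branch of $f^n$ that takes $y$ to $x'_0$. These sets are disjoint. They have volume $\asymp|\det Df^n(x'_0)|^{-1}$ and diameter at most $C\lambda^{-n}\le\delta$. By \eqref{deep} and Lemma \ref{distortion}(ii), the term of $T_n^\delta$ belonging to $x$ and $x'_0$ is at most
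\[
C\delta^{-d}\int_{V(x'_0)\cap B(x,2\delta)}\psi_{n-j_0}(x'')\,|Df^{n-j_0}(x'')\tau(x)|^{q_1}\,dx'' .
\]
Write $x''=x+z$. Then the weight of any set of trajectories is at most $C$ times the average, over $|z|\le2\delta$, of the $\nu_{n-j_0}^{\gamma+z}$-measure of the corresponding points $x''$. Each $\gamma+z$ is an $f$-curve. We have $|x''-x_m|\le\rho$, and $|f^jx''-x'_j|\le C\lambda^{-\ell}$ for $j\le n-\ell$. The points $x'_j$ with $j>n-\ell$ visit only frozen cubes. So the argument of Case I applies, with $\rho+\lambda^{-\ell}$ in place of $\rho$ for the points $x_j'$. This proves \eqref{three}.

A trajectory visits at most $Cn$ cubes, so $\sum_Qc_Q\le CnZ$. Hence
\[
\|c\|^2\le\max_Qc_Q\sum_Qc_Q\le Cn^2\rho^b\,\overline M_n^{\,2}.
\]
If we change the variables of some free cubes, then a simple trajectory that visits none of them is still a simple trajectory, with the same weight. So $Z^\flat$ satisfies \eqref{persist}. Since $\overline M_n\prec e^{\kappa n}$, the result follows from Lemma \ref{conc} and \eqref{three}.
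\end{proof}

To compute the mean of $Z^\flat$ we sort the trajectories by their homes, of which there are at most $C\rho^{-d}$. Fix a free cube $Q_0$ and all the variables except $\xi_{Q_0}$. Let $g$ be the map with $\xi_{Q_0}=0$. A simple trajectory with home $Q_0$ depends on $\xi_{Q_0}$ at one step only:
\begin{equation}\label{onestep}
\begin{gathered}
x_0,\dots,x_m\text{ is an orbit of the datum for }g,\\
x'_1=g(x'_0)+a\xi_{Q_0},\qquad Df(x'_0)=Dg(x'_0),\\
x'_1,\dots,x'_n\text{ is an orbit of }g .
\end{gathered}
\end{equation}
Here we used that $\chi_{Q_0}=1$ within distance $\rho/2$ of $Q_0$.

\subsection{Growth of $M_n$.}
\begin{lemma}\label{flat}
$M_n\prec e^{\kappa_0n}$.
\end{lemma}

\begin{proof}
We use Case I. By \eqref{onestep}, for each $x_0$ the point $x'_1$ has a density bounded by $Ca^{-d}$. By \eqref{sums} and \eqref{pressure} for the map $g$, the simple trajectories with home $Q_0$ have mean weight at most $Ca^{-d}e^{\kappa_0n/2}$. Hence
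\[
\E(Z^\flat|\GG)\le C\rho^{-d}a^{-d}e^{\kappa_0n/2}\le Ce^{\kappa_0n},
\]
once $\epsilon$ is fixed small enough.

The mass $\nu_n^\gamma(\gamma)$ is a H\"older function of $\gamma$ in the $C^1$ norm, with constant $e^{Cn}$. By Lemma \ref{net} with $C_0$ large, its supremum over all $f$-curves is at most $C(1+\max Z)$, where the maximum is over the list of data. So by Lemma \ref{traj},
\[
M_n\prec e^{\kappa n}\quad\text{implies}\quad M_n\prec e^{\kappa''n},\qquad
\kappa''=\max\{\kappa_0,\ \kappa-\tfrac12\epsilon b\log2\}.
\]
Starting from $\kappa=\log\Lambda$, we reach $\kappa_0$ in finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{tube}.}
Let $\delta=2^{-i}$ and $n=N_1i$. Define
\[
\Delta_i=\sup\big|T_n^\delta(\gamma,y,\Theta,q)-T_n^{2\delta}(\gamma,y,\Theta,q)\big|,
\]
where the supremum is over all plain $f$-curves and all $y,\Theta,q$ as in Case II. We show that $\E\Delta_i$ decays exponentially.

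Fix a plain datum and $y,\Theta,q$, and let $Z^\flat_\delta$ and $Z^\flat_{2\delta}$ be the corresponding weights. They have the same frozen cubes. In \eqref{onestep}, fix $x_0$ and $x'_1$, and change variables from $\xi_{Q_0}$ to $x'=x'_0$. The Jacobian is $a^{-d}|\det Dg(x')|$. So the simple trajectories with home $Q_0$ contribute to the mean of $Z_\delta^\flat$ the amount
\[
\int\sum_{x'_1}\Big(\int\phi_\delta(x'-x_m)\,\Psi(x')\,dx'\Big)|dx_m| ,
\]
where
\[
\Psi(x')=a^{-d}\,\vartheta\Big(\frac{x'_1-g(x')}a\Big)\,\psi(x')\prod_{j=1}^n\psi(x'_j)\;
\frac{|\Theta\,Dg^{n-1}(x'_1)\,Dg(x')\,\tau(x_m)|^q}{|\det Dg^{n-1}(x'_1)|}.
\]
The ranges of $x_m$ and $x'_1$, and the function $\Psi$, do not depend on $\delta$. On $B(x_m,2\delta)$ the oscillation of $\Psi$ is at most
\[
Ca^{-d-1}\delta^{q_0}\,\frac{\|Dg^{n-1}(x'_1)\|^{q_1}}{|\det Dg^{n-1}(x'_1)|}.
\]
The function $\phi_\delta-\phi_{2\delta}$ has integral zero. Summing over $x'_1$ by \eqref{sums} and \eqref{pressure}, and then over $Q_0$, we get
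\[
\big|\E(Z^\flat_\delta-Z^\flat_{2\delta}\,|\,\GG)\big|\le C\rho^{-d}a^{-d-1}\delta^{q_0}e^{\kappa_0n/2}\le C\delta^{q_0/4},
\]
by \eqref{kappa}. By Lemmas \ref{traj} and \ref{flat}, each of the two total weights differs from the corresponding conditional mean by an amount $\prec\rho^{b/2}e^{\kappa_0n}\le C\delta^{\beta b/4}$.

The function $T_n^\delta$ is H\"older in $(\gamma,y,\Theta,q)$, with constant $e^{Cn}$. So up to a bounded factor and an error $\delta$, the supremum defining $\Delta_i$ may be restricted to the data of Lemma \ref{net} and to $e^{Cn}$ values of $(y,\Theta,q)$. Therefore
\[
\Delta_i\prec\delta^{\min(\beta b,\,q_0)/4},
\]
and $\sum_i\Delta_i<\infty$ almost surely.

Finally let $q=d-s(f)$, which lies in $[q_0,q_1]$, and let $N\ge n$. The substitution $y=f^nx'$ in \eqref{defI} gives
\[
I_N^\delta(\gamma)=\int T_n^\delta\big(\gamma,y,Df^{N-n}(y),q\big)\prod_{j=1}^{N-n}\psi(f^jy)\,dy ,
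\]
and the same holds with $2\delta$ in place of $\delta$. The integrand vanishes outside $K^{N-n}$, and $T_n^\delta$ is homogeneous of degree $q$ in $\Theta$. Hence
\[
|I_N^\delta(\gamma)-I_N^{2\delta}(\gamma)|\le\Delta_i\,S_{N-n}.
\]
For bounded $i$ we have $I_N^\delta(\gamma)\le CS_N$ directly. Summing over the intermediate scales proves Theorem \ref{tube}, and with it Theorem \ref{main}.\qed

\section{Examples for Theorem \ref{main}}\label{examples}

\begin{example}\label{linear}
\emph{Linear maps.} Suppose that near $K_0$ the derivative of $f_0$ is a constant expanding matrix $A$, with spectral radius $\Lambda_0$. Let $E$ be the sum of the generalized eigenspaces for the eigenvalues of modulus less than $\Lambda_0$. Both $\|A^n\|$ and $\alpha_n$ equal $\Lambda_0^n$ up to polynomial factors, and $\|A^{-n}\|$ decays exponentially. So Condition [P] holds for every $A$, including matrices with complex eigenvalues or Jordan blocks. If $h$ is the topological entropy of $K_0$, then $P_{f_0}(q)=h-\log|\det A|+q\log\Lambda_0$. Thus Theorem \ref{main} applies whenever
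\[
\log|\det A|-\log\Lambda_0<h<\log|\det A| .
\]
This covers repellers of arbitrary expanding toral endomorphisms in this range of entropy.
\end{example}

\begin{example}\label{carpet}
\emph{Carpets.} Take an SFT-NC carpet in the sense of \cite{Y}, for $A=\mathrm{diag}(l,m)$ with $l>m$, whose rectangles are pairwise disjoint and whose transition matrix is primitive. It is a repeller of the planar map that agrees near each rectangle with the corresponding affine branch. Example \ref{linear} applies if $h>\log m$, and then $s(f_0)=1+(h-\log m)/\log l$.

For instance, let $l=7$ and $m=3$. Choose the rectangles in columns $0,2,4,6$ of the bottom row and in columns $0,6$ of the top row, and allow all transitions. By \cite{Be,Mc},
\[
\dim_HK_0=\log_3\big(4^{\log_73}+2^{\log_73}\big)\approx1.18,
\]
and by \cite{Pe} the Hausdorff measure in this dimension is infinite. On the other hand $s(f_0)=1+\log_72\approx1.36$. Almost every small perturbation has dimension close to $s(f_0)$, and has positive and finite measure in that dimension. So the null set in Theorem \ref{main} cannot be removed.
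\end{example}

\begin{example}
\emph{Conformal and bunched maps.} With $E=\{0\}$, Condition [P] is the bunching condition
$\|Df_0^n\|\,\|(Df_0^n)^{-1}\|^2\le C\theta^n$. It holds for every conformal repeller. For small $c\ne0$, the Julia set of $z^2+c$ is a Jordan curve of dimension strictly between $1$ and $2$ \cite{Ru}. So for almost every small $C^r$ perturbation of this map of the real plane, the invariant Jordan curve has positive and finite Hausdorff measure in its dimension.
\end{example}

\begin{example}
\emph{A dominant direction.} If $E$ is a hyperplane field, the first inequality of Condition [P] gives $\|Df_0^n\|\asymp\alpha_n$, and the second follows from expansion. In particular Theorem \ref{main} applies to every repeller in $\R^2$ or $\T^2$ with a dominated splitting and $1<s(f_0)<2$, however far it is from conformal.
\end{example}

\section{Problems}\label{problems}
We end with four cases that our argument does not reach.\\

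\emph{Question 1.} Is Condition [P] necessary? Without it the iterates of a segment may fold, and Lemma \ref{distortion} is no longer available. Is there an open set of surface repellers with $s(f)>1$ on which the Hausdorff measure is zero or infinite?\\

\emph{Question 2.} What happens when $s(f)\le d-1$? For dominated irreducible planar self-affine sets of dimension less than one, positivity of the Hausdorff measure is governed by a separation condition on the projections \cite{BKY}. Is there a similar criterion for typical repellers in every dimension?\\

\emph{Question 3.} Does the conclusion of Theorem \ref{main} hold on an open dense set of maps? Does it hold for typical $C^\infty$ or real analytic perturbations? Our proof needs amplitudes $a_k$ that decay only exponentially, so $r$ is arbitrary but finite.\\

\emph{Question 4.} Let $A$ be an expanding $2\times2$ integer matrix whose eigenvalues are irrational and have different moduli. Does every repeller of $A$ of dimension between $1$ and $2$ have positive and finite Hausdorff measure, without any perturbation? This refines Question 2 of \cite{Y}.

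\end{document}
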